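\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mc}{\mathcal}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Hs}{\mathfrak{D}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\dist}{\operatorname{dist}}

\title{Blowing up closed orbits and the smooth closing lemma\\ on hyperbolic energy surfaces}
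\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Hamiltonian structure on a 3--manifold is a nowhere vanishing closed 2--form. Every regular energy surface in a symplectic 4--manifold carries one. Herman showed that the $C^\infty$ closing lemma fails for certain Hamiltonian structures on $T^3$ with irrational cohomology class. We show that this cannot happen on a hyperbolic 3--manifold: in every real cohomology class, the closed orbits of a $C^\infty$--generic Hamiltonian structure are dense and equidistributed. No contact type, stability or rationality assumption is made. On an arbitrary closed oriented 3--manifold, we show that the only obstruction to generic equidistribution is homological. The proofs use Seiberg--Witten Floer homology.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Let $Y$ be a closed connected oriented 3--manifold. A \emph{Hamiltonian structure} on $Y$ is a closed 2--form $\omega$ which vanishes nowhere. Its kernel is a line field, which we orient so that a 1--form $\theta$ is positive on it when $\theta\wedge\omega>0$. A closed leaf of this line field is called a \emph{closed orbit}. For example, if $\lambda$ is a contact form then the closed orbits of $d\lambda$ are the embedded Reeb orbits. If $Y$ is a regular level of a function $H$ on a symplectic 4--manifold $(M,\Omega)$, then the closed orbits of $\Omega|_Y$ are the periodic orbits of $H$ in $Y$. Every Hamiltonian structure arises in this way. Perturbing $H$ amounts to perturbing $\omega$ within its cohomology class.

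When Hutchings and Sullivan \cite{HS} computed the embedded contact homology (ECH) of $T^3$, they conjectured that ECH agrees with Seiberg--Witten Floer homology. They noted, following Mrowka, that this would force every Reeb flow in dimension three to have a closed orbit. Taubes proved both statements \cite{T1,T2}. Using the Weyl law of Cristofaro-Gardiner, Hutchings and Ramos \cite{CGHR}, Irie \cite{I1,I2} then showed that for a $C^\infty$--generic contact form the closed orbits are dense and equidistributed. Analogous results for area-preserving surface diffeomorphisms are due to Asaoka--Irie \cite{AI}, Cristofaro-Gardiner--Prasad--Zhang \cite{CPZ}, Edtmair--Hutchings \cite{EH} and Prasad \cite{P1}. Chen \cite{Chen} treated a class of Hamiltonians which includes the classical mechanical ones, and Cardona--Edtmair--Prasad \cite{CEP} obtained equidistribution near rational stable hypersurfaces.

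One would like to know for which energy surfaces such statements hold. This is the smooth closing problem in two degrees of freedom; see Fish--Hofer \cite{FH} for a discussion, and Prasad \cite{P2} for results on arbitrary energy surfaces in $\R^4$. In low regularity there is no obstruction, by Pugh--Robinson \cite{PR}. The smooth results above use two things. The first is a geometric condition, such as contact type, which gives a priori bounds on the lengths of orbits. The second is rationality of the class $[\omega]$.

Rationality cannot simply be dropped. A constant 2--form on $T^3$ with rationally independent coefficients has no closed orbit (Zehnder \cite{Z}). If the coefficients are Diophantine, then by a theorem of Herman \cite{He}, neither does any cohomologous form which is $C^\infty$--close to it. The purpose of this paper is to show that, for a large class of 3--manifolds, this phenomenon requires tori with incommensurable areas.

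\subsection{The closing lemma}

For $c\in H^2(Y;\R)$, let $\mc H_c$ denote the space of Hamiltonian structures in the class $c$, with the $C^\infty$ topology. This is a Baire space. We call $c$ \emph{rational} if it is a real multiple of a class in $H^2(Y;\Q)$. We call a set of real numbers \emph{commensurable} if it is contained in $a\Q$ for some $a\in\R$.

\begin{definition}
The closed orbits of $\omega$ are \emph{equidistributed} if there is a sequence $\Gamma_k$ of finite positive linear combinations of closed orbits such that $\int_{\Gamma_k}\eta\to\int_Y\eta\wedge\omega$ for every 1--form $\eta$.
\end{definition}

This implies that the union of the closed orbits is dense. Our main result is the following.

\begin{theorem}
\label{thm:main}
Let $Y$ be a closed oriented hyperbolic 3--manifold and let $c\in H^2(Y;\R)$ be any class. Then for a residual set of $\omega\in\mc H_c$, the closed orbits of $\omega$ are equidistributed. More generally, this conclusion holds if either:
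\begin{enumerate}
\item[(a)] $Y$ is irreducible and not a graph manifold, and the values of $c$ on embedded tori are commensurable; or
\item[(b)] $Y$ is arbitrary and $c$ is rational.
\end{enumerate}
\end{theorem}

Embedded tori in a hyperbolic manifold are nullhomologous, so (a) includes the hyperbolic case. Case (a) is the point of the theorem; case (b) comes out of an intermediate step in its proof.

\begin{corollary}
\label{cor:closing}
Let $H$ be a smooth function on a symplectic 4--manifold $(M,\Omega)$, and let $Y$ be a compact component of a regular level set. Suppose that $Y$ is hyperbolic, or more generally that $(Y,[\Omega|_Y])$ satisfies (a) or (b). Then for every $y\in Y$ there are functions $H'$, arbitrarily $C^\infty$--close to $H$ and equal to $H$ outside a given neighborhood of $Y$, such that $H'(y)=H(y)$ and $y$ is a periodic point of $H'$.
\end{corollary}

On a general 3--manifold there is an evident necessary condition for equidistribution, obtained by taking $\eta$ to be closed. Generically it is also sufficient.

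\begin{theorem}
\label{thm:criterion}
For any $Y$ and $c$, there is a residual set of $\omega\in\mc H_c$ for which the following are equivalent:
\begin{enumerate}
\item[(i)] The closed orbits of $\omega$ are equidistributed.
\item[(ii)] The class $\PD(c)\in H_1(Y;\R)$ lies in the linear span of the classes of closed orbits.
\end{enumerate}
\end{theorem}

\subsection{The idea of the proof}

The proof has three parts. We use Seiberg--Witten Floer homology directly, since ECH is not defined in this generality.

\subsubsection{Spanning the homology}

Following Taubes \cite{T1,T3}, we perturb the Seiberg--Witten equations by $r\omega$. A solution has a \emph{mass} $m$, which is roughly the $L^1$ norm of its curvature. As $r\to\infty$, solutions of bounded mass converge to unions of closed orbits.

In the contact case the action controls the mass. In general it does not. We therefore use the family $\omega+E\,d\theta$, where $\theta\wedge\omega>0$, in the spirit of Struwe's monotonicity argument \cite{St}. The derivative of a normalized critical value with respect to $E$ is comparable to $m$. We prove that its derivative with respect to $r$ is $O(r^{-21/20}m)$. Thus the cost of letting $r\to\infty$ can be paid by a slight decrease of $E$.

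It follows that each Seiberg--Witten basic class yields closed orbits in a prescribed homology class, for some small $E$. By virtual fibering, if $Y$ is hyperbolic then generically the closed orbits span $H_1(Y;\R)$.

\subsubsection{Blowing up}

A generic closed orbit $\gamma$ can be replaced by an invariant solid torus carrying any prescribed flux, positive or negative. This does not affect the flow elsewhere, and it changes $[\omega]$ by an arbitrary multiple of $\PD[\gamma]$. If the closed orbits span the homology, we can thus make $\omega$ exact.

\subsubsection{The exact case}

Here we want to show that adding $t\,d\eta$ to $\omega$ produces an orbit on which $\eta$ has positive integral. This perturbation adds a linear function $P$ to the normalized Chern--Simons--Dirac functional. We switch it on in two stages, using a nonlinear function of $P$. At a moderate value of $r$ we switch it on where $P$ is very large. This is free, because there are no solutions there. At a huge value of $r$ we switch on the rest. This is nearly free if the desired orbits do not exist. Returning to the moderate value of $r$, we find that the perturbation has hardly changed the spectral invariant. This contradicts a Weyl law.

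\subsubsection{The rest of the paper}

Section~\ref{sec:solutions} contains the estimates for individual solutions, and Section~\ref{sec:spectral} sets up the spectral invariants. In Section~\ref{sec:span} we find closed orbits in prescribed homology classes. The exact case is treated in Section~\ref{sec:exact}, and the blow-up in Section~\ref{sec:blowup}. The results stated above are proved in Section~\ref{sec:proofs}. Section~\ref{sec:remarks} discusses what remains open.

\subsubsection{Index of frequently used notation}

\begin{tabular}{ll}
$a$, $b$, $\cs$ & connection form, curvature, Chern--Simons functional, \S\ref{sec:equations}\\
$m$ & mass of a solution, \S\ref{sec:mass}\\
$e(\omega)$ & Euler class of the plane field $(\Ker\omega)^\perp$, \S\ref{sec:mass}\\
$\ind$ & relative Morse index, \S\ref{sec:sf}\\
$\omega_{E,t}$ & the form $\omega+E\,d\theta+t\,d\eta$, \S\ref{sec:complex}\\
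$T$, $P$ & the integrals of $\theta\wedge b$ and $\eta\wedge b$, \S\ref{sec:complex}\\
$f_\mu$ & perturbed functional with parameter $\mu=(r,E,\chi)$, \S\ref{sec:complex}\\
$\mc A_\mu$, $F(\mu)$ & normalized functional and spectral invariant, \S\ref{sec:invariant}\\
$V(\omega)$ & span of the classes of nondegenerate closed orbits, \S\ref{sec:generic}
\end{tabular}

\section{Solutions of the Seiberg--Witten equations}
\label{sec:solutions}

In this section we study individual solutions. The material in \S\ref{sec:mass} and \S\ref{sec:concentration} is a version of results of Taubes \cite{T1,T3}; see also \cite{EPT}. We include short proofs of the statements in the form needed here. The estimate in \S\ref{sec:sf} refines Taubes's spectral flow estimate by making the error linear in the mass.

\subsection{The equations}
\label{sec:equations}

We follow the conventions of Kronheimer--Mrowka \cite{KM}. Fix a metric $g$ with injectivity radius greater than $1$, a spin-c structure $\s$ with spinor bundle $S$, and a spin-c connection $B_0$. Write a spin-c connection as $B=B_0-ia$ with $a$ a real 1--form. If $B^t$ is the induced connection on $\det S$, put
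\[
b:=\tfrac i2F_{B^t}=b_0+da,\qquad \cs(a):=\tfrac12\int a\wedge da+\int a\wedge b_0 .
\]
Thus $b$ is a real closed 2--form in the class $\pi c_1(\s)$.

For a 1--form $\nu$, let $\nu\cdot$ denote $-i$ times Clifford multiplication by $\nu$. In an oriented orthonormal frame the operators $e_j\cdot$ multiply like the Pauli matrices, and $D_B=i\sum e_j\cdot\nabla_j$. Define the 1--form $q(\psi)$ by $\langle q(\psi),\nu\rangle=\langle\nu\cdot\psi,\psi\rangle$. Then $q(\psi)\cdot\psi=|\psi|^2\psi$, and the Weitzenb\"ock formula reads
\begin{equation}
\label{eq:W}
D_B^2=\nabla^*\nabla+\tfrac14\mathrm{scal}-(*b)\cdot{}.
\end{equation}
For a Hamiltonian structure $\omega$ and $r\ge1$, we consider the equations
\begin{equation}
\label{eq:SW}
*b=r\bigl(*\omega-q(\psi)\bigr),\qquad D_B\psi=0 .
\end{equation}
Throughout this section $\omega$ ranges over a $C^\infty$--compact set $\mc K$ of Hamiltonian structures, which need not be cohomologous. Constants depend only on $\mc K$, $g$, $B_0$ and any fixed forms named in the statement. Inner products are real, and $\|\cdot\|$ is the $L^2$ norm.

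\subsection{The mass}
\label{sec:mass}

The equations \eqref{eq:SW} are conformally invariant: one replaces $g$ by $e^{2\phi}g$ and $\psi$ by $e^{-\phi}\psi$, keeping $B^t$ fixed. In this subsection and the next we use the metric $|\omega|g$, in which $|\omega|=1$.

Split $S=L\oplus L^\perp$ into the $+1$ and $-1$ eigenbundles of $(*\omega)\cdot{}$. Write $\psi=\alpha+\beta$ accordingly. Then $c_1(\s)=2c_1(L)+e(\omega)$, where $e(\omega)$ is the Euler class of the suitably oriented plane field $(\Ker\omega)^\perp$. In particular $e(\omega)$ does not depend on $\s$ and is locally constant in $\omega$. Let $\nabla'$ be the diagonal part of $\nabla$. The off-diagonal part is a tensor which does not depend on $B$.

By \eqref{eq:W} and \eqref{eq:SW},
\begin{equation}
\label{eq:second}
\nabla^*\nabla\psi+\tfrac14\mathrm{scal}\,\psi-r(\alpha-\beta)+r|\psi|^2\psi=0 .
\end{equation}
The maximum principle gives $|\psi|^2\le1+C/r$. So we can fix $C'$ such that
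\[
w:=1+C'/r-|\alpha|^2\ge1/r,\qquad m:=r\int w\ge1 .
\]
We call $m$ the \emph{mass} of the solution. Note that $\bigl|1-|\alpha|^2\bigr|\le Cw$.

\begin{lemma}
\label{lem:apriori}
Every solution of \eqref{eq:SW} satisfies:
\begin{enumerate}
\item[(a)] $m\le Cr$, $|\nabla\psi|\le Cr^{1/2}$, and $|\nabla^kb|\le C_kr^{1+k/2}$ for all $k\ge0$.
\item[(b)] $\|\nabla\psi\|^2+r\|\nabla'\beta\|^2+r^2\|\beta\|^2\le Cm$.
\item[(c)] $\int|b|\le Cm$. If $\theta\wedge\omega>0$ for all $\omega\in\mc K$, then $\int\theta\wedge b\ge m/C-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first bound is clear. After multiplying the metric by $r$, both $\psi$ and $b$ are bounded, and the equations have bounded coefficients. The other bounds follow from elliptic regularity in a local Coulomb gauge on balls of fixed size.

(b) Pairing \eqref{eq:second} with $\psi$ gives $\|\nabla\psi\|^2\le r\int|\alpha|^2(1-|\alpha|^2)+C\le Cm$. Now pair \eqref{eq:second} with $\beta$, and integrate by parts in the term which couples $\alpha$ to $\nabla'\beta$. This gives
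\[
\|\nabla'\beta\|^2+r\|\beta\|^2\le C\|\beta\|\,(1+\|\nabla\psi\|)\le C\|\beta\|\,m^{1/2},
\]
and (b) follows.

(c) We have $q(\psi)=|\alpha|^2*\omega+O(|\beta|)$. So $\|b-rw\omega\|\le Cm^{1/2}$ by (b). Both assertions follow.
\end{proof}

\subsection{Solutions of bounded mass}
\label{sec:concentration}

An \emph{orbit set} is a finite, possibly empty, sum of closed orbits with positive integer multiplicities.

\begin{proposition}
\label{prop:concentration}
Consider a sequence of solutions of \eqref{eq:SW} with $r_k\to\infty$, $\omega_k\to\omega$, and bounded masses $m_k$. After passing to a subsequence, there is an orbit set $\Gamma$ of $\omega$ such that $2\PD[\Gamma]=c_1(\s)-e(\omega)$ and, for every 1--form $\eta$,
\begin{equation}
\label{eq:limit}
\limsup_{k\to\infty}\Bigl(\int\eta\wedge b_k-C_\eta\,m_k^{1/2}\Bigr)\le2\pi\int_\Gamma\eta .
\end{equation}
The constant $C_\eta$ does not depend on the bound on the masses.
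\end{proposition}

\begin{proof}
For large $k$ we identify $L_k$ unitarily with $L$, and we drop the index $k$. The connection $\nabla'$ on $L$ has real curvature $b'=b+O(1)$. Define $J:=b'+d\langle\nabla'\alpha,i\alpha\rangle$, so that
\[
J(X,X')=2\langle i\nabla'_X\alpha,\nabla'_{X'}\alpha\rangle+(1-|\alpha|^2)\,b'(X,X').
\]
By Lemma~\ref{lem:apriori},
\[
\int|\nabla'\alpha|^2+r^{-1}|b'|^2+r(1-|\alpha|^2)^2\le Cm .
\]
The $\Gamma$--convergence theorem of Parise--Pigati--Stern \cite{PPS} states that if $|\alpha|\le1$ and this integral stays bounded as $r\to\infty$, then a subsequence of the forms $J$ converges as currents to $2\pi\Gamma$, where $\Gamma$ is an integral 1--cycle dual to $c_1(L)$. We can arrange that $|\alpha|\le1$ by dividing by a constant $1+O(1/r)$, which does not change the limit of $J$. Stokes's theorem gives $|\int\eta\wedge(J-b)|\le C_\eta m^{1/2}$, and hence \eqref{eq:limit}.

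It remains to show that $\Gamma$ is an orbit set. In a local frame with $e_3=*\omega$, the Dirac equation says that $\nabla'_3\alpha$ and $(\nabla'_1+i\nabla'_2)\alpha$ are $O(1+|\nabla'\beta|)$. Therefore
\[
J=\bigl(2|\nabla_1'\alpha|^2+r(1-|\alpha|^2)^2\bigr)\omega+O\bigl(1+|\nabla'\alpha|+r|\beta|\bigr)+O\bigl(|\nabla'\alpha||\nabla'\beta|\bigr).
\]
By Lemma~\ref{lem:apriori}(b), the second term is bounded in $L^2$ and the third tends to zero in $L^1$. So $\Gamma$ is the sum of an $L^2$ form and a nonnegative measure times $\omega$. Since $\Gamma$ is singular with respect to Lebesgue measure, its tangent vector spans $\Ker\omega$ positively, almost everywhere on $\Gamma$.

An integral 1--cycle is a sum, without cancellation, of simple closed Lipschitz curves \cite[4.2.25]{Fe}. Each of these must be a closed orbit. There are finitely many, because the lengths of closed orbits are bounded below.
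\end{proof}

\subsection{Spectral flow}
\label{sec:sf}

We return to the metric $g$. The extended Hessian of the Chern--Simons--Dirac functional at $(B,\Psi)$ is the self-adjoint operator
\[
\Hs(B,\Psi)=\begin{pmatrix}\Hs_0&K_\Psi^*\\K_\Psi&D_B\end{pmatrix}
\quad\text{on }(\Omega^1\oplus\Omega^0)\oplus\Gamma(S),
\]
where $\Hs_0(\nu,\phi)=(*d\nu+d\phi,\,d^*\nu)$ and $K_\Psi(\nu,\phi)=\nu\cdot\Psi+i\phi\Psi$. Let $\ind(B,\Psi)$ be minus the real spectral flow from $\Hs(B_0,0)$ to $\Hs(B,\Psi)$. The convention for zero eigenvalues will not matter.

\begin{proposition}
\label{prop:sf}
If $(B,\psi)$ solves \eqref{eq:SW} and $\Psi=\sqrt{2r}\,\psi$, then
\[
\bigl|\cs(a)+2\pi^2\ind(B,\Psi)\bigr|+\dim\Ker\Hs(B,\Psi)\le Cr^{19/20}m .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1}\quad We first remove the spinor. Let $\Hs^s:=\Hs(B,s\psi)$ for $0\le s\le\sqrt{2r}$. The map $K_\psi$ is $|\psi|$ times an isometry between real bundles of rank four. By the Pauli relations, the first order terms in $D_BK_\psi+K_\psi\Hs_0$ cancel, leaving a tensor bounded by $C|\nabla\psi|$. Hence
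\[
(\Hs^s)^2\ge\nabla^*\n... 
\]
\end{proof}

\end{document}
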